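\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathfrak L}
\newcommand{\NN}{\mathfrak N}
\newcommand{\Sp}{\mathrm S}
\newcommand{\bo}{\bar\omega}
\newcommand{\n}{\mathbf n}

\title[The 3-wave kinetic equation for long times]{Long time derivation of the 3-wave kinetic equation for a stochastic KdV type equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the lattice Zakharov--Kuznetsov equation with a quadratic nonlinearity of size $\lambda$, saturated at a large amplitude, and a noise of rate $\nu$ in the Fourier phases. The data are out of equilibrium, and the size of the lattice is sent to infinity first. For $d\ge3$ and $\lambda^2|\ln\lambda|^{60}\le\nu\to0$, we prove that the two point correlation function converges to the solution of the 3-wave kinetic equation with exact resonances, for as long as this solution stays bounded. For fixed $\nu$ and $d\ge2$ we obtain the broadened equation, with a rate. Without noise, we verify the kinetic prediction up to a logarithmic factor from the kinetic time.
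\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Wave turbulence theory predicts that the spectrum of a dispersive system with random data and a nonlinearity of size $\lambda$ solves a kinetic equation on the time scale $t\sim\lambda^{-2}$. A standard model for the 3-wave theory is the Zakharov--Kuznetsov (ZK) equation
\[
\partial_t\psi=-\Delta\partial_{x_1}\psi+\lambda\partial_{x_1}(\psi^2).
\]

The 4-wave theory is the better understood. Lukkarinen and Spohn \cite{LS} reached the kinetic time for the lattice Schr\"odinger equation at equilibrium. Deng and Hani derived the kinetic equation from the continuum cubic Schr\"odinger equation, first for short kinetic times \cite{DH1} and then on its whole lifespan \cite{DH2}. Their box size is a power of $\lambda^{-1}$. Damped and driven variants are studied in \cite{DK,GH}.

For 3-wave systems, Faou \cite{Fa} put a noise in the Fourier phases, derived the linearized kinetic equation, and left the nonlinear one open. The works \cite{ACG} and \cite{Ma}, the latter on a viscous ZK equation, stop a small power short of the kinetic time.

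The closest work is that of Staffilani and Tran \cite{ST}, extended to inhomogeneous data in \cite{HRST}. Their theorem concerns the stochastic lattice ZK equation in infinite volume, for $d\ge2$ and a short kinetic time. It splits the two point function into a leading part and a part that vanishes in measure. A resonance broadening $\ell>0$ is then inserted by hand in the leading part, and the modified function converges to the solution of the broadened equation. No limit is identified for the two point function itself.

We remove both the broadening and the restriction to short times.

\begin{theorem}[Informal version of Theorem \ref{main}]
Let $d\ge3$. Suppose that the noise tends to zero with $\lambda$, and that its rate exceeds the collision rate $\lambda^2$ by a fixed power of $|\ln\lambda|$. Then the infinite volume two point function of the lattice ZK equation converges to the solution of the 3-wave kinetic equation with exact resonances, on every interval on which this solution is bounded.
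\end{theorem}

As far as we know, this is the first derivation of a nonlinear 3-wave kinetic equation beyond short kinetic times. The noise may be of size $\lambda^\theta$ for any $0<\theta<2$, whereas \cite{HRST} takes a small $\theta\le1$.

Our setting differs from that of \cite{ST} in three ways, so the theorem does not formally contain theirs. We use the independent phase noises of \cite{Fa}, while the noise of \cite{ST} is correlated so as to leave triads undamped. We saturate the nonlinearity at an arbitrary negative power of $\lambda$; see Remark \ref{blow}. Finally, our initial spectrum is continuous and positive. We do not reach the kinetic time without noise, and for $d=2$ we obtain only the broadened equation.

\subsection{Novelties of the approach}\ \smallskip

{\bf (i) The noise in infinite volume.} As the volume grows, the phase noise turns into a damping and a Gaussian forcing whose spectrum is that of the solution. One expansion in Gaussian variables then covers all kinetic times.

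{\bf (ii) Cumulants in a Wiener algebra.} We bound the cumulants of the Duhamel iterates by a direct induction, with no classification of graphs and no crossing estimates. The cumulant hierarchy was proposed for this purpose in \cite{LM}, and was used by Dymov for subkinetic times (see the account in \cite{LPV}). The principle of integrating one resolvent per loop comes from \cite{EY,LS}. The vertex compensates for the degeneracy at $\sin k^1=0$, as Ma \cite{Ma} observed in the continuum.

{\bf (iii) The remainder.} As in \cite{CG,DH1}, we linearize around a truncated expansion. The inverse of the linearized operator is obtained by differentiating that expansion, and needs no new estimate.

{\bf (iv) Exact resonances.} We show that the resonance measure is well defined away from four hyperplanes. The interactions for which we have no uniform bound are all decays of a wave into two waves of smaller frequency. They damp, and a maximum principle controls them.

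\section{Settings and main result}

\subsection{The set up}
Let $\T^d=(\mathbb R/2\pi\Z)^d$, with normalized measure $dk$. Let $\Lambda=(\Z/(2D+1)\Z)^d$, $N=|\Lambda|$, and $\hat\psi(k)=N^{-1/2}\sum_x\psi(x)e^{-ik\cdot x}$ for $k$ in the dual lattice $\Lambda_*\subset\T^d$. Set
\[
\bo(k)=\sin k^1,\qquad \omega(k)=\sin k^1\sum_{j=1}^d\sin^2k^j .
\]
The operators $\nabla$ and $A$ with symbols $i\bo$ and $i\omega$ have range at most $3$ for the norm $|x|=\max_j|x^j|$.

Fix $\varsigma>0$ and a smooth function $F_1$, bounded and Lipschitz, with $F_1(z)=z^2$ on $[-1,1]$. Put $R=\lambda^{-\varsigma}$ and $F(z)=R^2F_1(z/R)$. For $0\le\nu\le1$, the real field $\psi$ solves
\begin{equation}\label{ZK}
d\hat\psi(k)=i\omega(k)\hat\psi(k)\,dt+i\lambda\bo(k)\widehat{F(\psi)}(k)\,dt+i\sqrt{2\nu}\,\hat\psi(k)\circ dW_k .
\end{equation}
The $W_k$, $k\neq0$, are real Brownian motions, independent except for $W_{-k}=-W_k$. The noise preserves every $|\hat\psi(k)|$.

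Let $u_0$ be continuous, even and strictly positive on $\T^d$. Initially the $\hat\psi(k)$ are centered complex Gaussians of variance $u_0(k)$, independent except for the reality condition. As in \cite{ST}, the modes with $k^1=0$ are set to zero. They remain zero.

\begin{remark}\label{blow}
Without saturation the lattice equation is not globally solvable. Let $\nu=0$ and $3\mid 2D+1$. Then $\psi=2\operatorname{Re}(ze^{2\pi ix^1/3})$ is a solution if $\dot z=i\omega z+i\lambda\bo\bar z^2$, with $\omega,\bo$ evaluated at $(2\pi/3,0,\dots,0)$. The quantity $\omega|z|^2+\frac23\lambda\bo\operatorname{Re}z^3$ is conserved and $\frac d{dt}|z|^2=2\lambda\bo\operatorname{Im}z^3$. Hence $z$ blows up if $z(0)^3/i$ is large and positive. Our limits do not depend on $\varsigma$ or $F_1$.
\end{remark}

For a stationary field $X$ on $\Z^d$, define the spectral density by $\operatorname{Cov}(X(x),X(y))=\int\Sp[X]e^{ik\cdot(x-y)}dk$. For jointly stationary fields,
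\begin{equation}\label{tri}
\big|\sqrt{\Sp[X]}-\sqrt{\Sp[X']}\big|\le\sqrt{\Sp[X-X']}\quad\text{a.e.}
\end{equation}
Given an even function $\mathsf u_t(k)\ge0$, consider on $\Z^d$ the equation
\begin{equation}\label{MV}
d\psi=\big((A-\nu)\psi+\lambda\nabla F(\psi)\big)dt+dM .
\end{equation}
Here $\psi_0$ is centered Gaussian with $\Sp[\psi_0]=u_0$, and $M$ is an independent Gaussian martingale with $\Sp[M_t]=2\nu\int_0^t\mathsf u_s\,ds$. The drift is globally Lipschitz for the norm $\sum_xe^{-|x|}|\psi(x)|$, so \eqref{MV} is well posed.

\begin{proposition}\label{infvol}
Fix $\lambda$ and $\nu$. There is a locally Lipschitz map $t\mapsto u^\lambda_t\in L^\infty(\T^d)$ such that, for every continuous $g$, the solution of \eqref{ZK} satisfies
\[
\lim_{D\to\infty}\frac1N\sum_{k\in\Lambda_*}|\hat\psi_t(k)|^2g(k)=\int u_t^\lambda\,g\,dk\quad\text{in }L^2(\mathbb P).
\]
It converges locally in law to the solution of \eqref{MV} with $\mathsf u=u^\lambda$, and for that solution $\Sp[\psi_t]=u_t^\lambda$.
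\end{proposition}

\subsection{The kinetic equation and the main theorem}
Throughout, $q=k-p$ and $\Omega=\omega(p)+\omega(q)-\omega(k)$. For $\ell>0$ put
\begin{gather*}
\mathcal N[u](k,p)=\bo(k)u(p)u(q)-\big(\bo(p)u(q)+\bo(q)u(p)\big)u(k),\\
\mu_{k,\ell}(dp)=\frac{\ell\,dp}{\ell^2+\Omega^2},\qquad
\mathcal C_\ell(u)(k)=4\bo(k)\int\mathcal N[u](k,p)\,\mu_{k,\ell}(dp).
\end{gather*}
The kinetic equation is
\begin{equation}\label{KE}
\partial_\tau u=\mathcal C_\ell(u),\qquad u|_{\tau=0}=u_0 .
\end{equation}
For the wave action $f=u/|\bo|$ this is the equation of \cite{ST}, up to a constant factor in time.

To define the case $\ell=0$, consider
\begin{equation}\label{root}
2\gamma\big(d-1+4\gamma^2(1-\gamma^2)\big)=d+1-2\gamma^2 .
\end{equation}
The difference of the two sides is negative at $0$, positive at $1$ and negative at $+\infty$. By Descartes' rule there is exactly one root $\gamma_*\in(0,1)$. Set
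\[
k_*=2\arccos\gamma_*,\qquad Z=\{0,\pi,\pm k_*\},\qquad G=\{k:k^1\notin Z\}.
\]
For $d\ge3$ and $k\in G$, Lemma \ref{res} shows that $\mu_{k,\ell}$ converges to a finite measure $\mu_{k,0}=\pi\delta(\Omega)dp$. This defines $\mathcal C_0$. A \emph{solution} of \eqref{KE} is a bounded, nonnegative, continuous function on $[0,T]\times\T^d$ that satisfies the equation for every $k$. When $\ell=0$, we replace $\T^d$ by $G$.

\begin{theorem}\label{main}
Let $\LL=|\ln\lambda|$, and let $\mathcal K$ be any compact subset of $G$.
\begin{enumerate}
\item[(i)] Let $d\ge3$ and $\ell=0$. Equation \eqref{KE} has a local solution, and solutions are unique. Let $u$ be a solution on $[0,T]$, with $T<\infty$ arbitrary, and let $\lambda^2\LL^{60}\le\nu(\lambda)\to0$. Then $u_t^\lambda$ is uniformly bounded for small $\lambda$ and $t\le T\lambda^{-2}$, and
\[
\lim_{\lambda\to0}\ \sup_{\tau\le T}\|u^\lambda_{\tau\lambda^{-2}}-u_\tau\|_{L^\infty(\mathcal K)}=0 .
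\]
In particular the convergence holds in $L^p(\T^d)$ for all $p<\infty$.
\item[(ii)] Let $d\ge2$, fix $\nu\in(0,1]$, and let $u$ be a solution on $[0,T]$ with $\ell=3\nu$. For small $\lambda$,
\[
\sup_{\tau\le T}\|u^\lambda_{\tau\lambda^{-2}}-u_\tau\|_{L^\infty(\T^d)}\le C\lambda^2\LL^{56}.
\]
\item[(iii)] Let $d\ge3$ and $\nu=0$. If $t=t(\lambda)\to\infty$ and $t\le\lambda^{-2}\LL^{-60}$, then
\[
\frac{u_t^\lambda-u_0}{\lambda^2t}\longrightarrow\mathcal C_0(u_0)\quad\text{in }L^\infty(\mathcal K).
\]
\end{enumerate}
\end{theorem}

The proof also shows that the field is asymptotically Gaussian; see \eqref{gaussout}. We have not optimized the exponent $60$.

We use two standard facts about Gaussian spaces. The Poincar\'e inequality states that $\|X-\E X\|_p\le C_p\||DX|\|_p$ for $p\geq 2$, where $DX$ is the Malliavin gradient \cite{Pi}. Hypercontractivity states that $\|X\|_p\le p^{n/2}\|X\|_2$ for $p\ge2$ and a Hilbert space valued polynomial $X$ of degree at most $n$ \cite[Chapter 5]{Ja}.

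\section{The infinite volume limit}

We prove Proposition \ref{infvol}. In this section constants depend on $\lambda$, $\nu$ and the time horizon, but not on $D$. The law of $\psi$ is translation invariant. In It\^o form, \eqref{ZK} is \eqref{MV} with a martingale $M^D$ satisfying
\[
d\langle M^D(x),M^D(y)\rangle=2\nu\big(Q_t(x-y)-\tilde Q_t(x+y)\big)dt,
\]
where $Q(z)=N^{-1}\sum_k|\hat\psi(k)|^2e^{ik\cdot z}$ and $\tilde Q(z)=N^{-1}\sum_k\hat\psi(k)^2e^{ik\cdot z}$.

{\bf Step 1: Concentration.} Let $\mathsf J^{t,s}$ be the propagator of the linearized equation in the Fourier basis. The noise and $A$ act unitarily, so $\|\mathsf J^{t,s}\|\le C$ pathwise. The Malliavin derivative of $\psi_t$ in $W_p$ at time $s$ is $\mathsf J^{t,s}$ applied to the vector with entries $\pm i\sqrt{2\nu}\hat\psi_s(\pm p)$ at $\pm p$. Since $\E\hat\psi_t(k)=0$, the Poincar\'e and Cauchy--Schwarz inequalities give
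\[
\E|\hat\psi_t(k)|^4\le C+C\int_0^t\E\sum_p|\mathsf J^{t,s}_{kp}|^2|\hat\psi_s(p)|^4\,ds .
\]
Sum over $k$, use $\sum_k|\mathsf J_{kp}^{t,s}|^2\le C$, and apply Gr\"onwall's lemma:
\begin{equation}\label{four}
\sum_k\E|\hat\psi_t(k)|^4\le CN .
\end{equation}
The Poincar\'e inequality now yields
\[
\operatorname{Var}Q_t(z)\le\frac C{N^2}\,\E\Big[\|\psi_t\|_{\ell^2}^2\Big(1+\int_0^t\max_p|\hat\psi_s(p)|^2ds\Big)\Big]\le CN^{-1/2}.
\]
A translation by $y$ changes $\tilde Q(z)$ into $\tilde Q(z+2y)$, and $2D+1$ is odd. Thus $\E|\tilde Q_t(z)|^2$ does not depend on $z$. By Parseval's identity and \eqref{four}, it is at most $C/N$.

{\bf Step 2: Limit points.} The process $Q_t(z)$ has no martingale part, and $|\partial_tQ_t(z)|\le CQ_t(0)^{1/2}$. Along a subsequence, $\E Q_t(z)$ therefore converges for all $z$, locally uniformly in $t$. By \eqref{four} the limits are the Fourier coefficients of some $\mathsf u_t\ge0$, bounded in $L^2$.

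Continuous martingales whose brackets converge in probability to a deterministic limit converge in law to a Gaussian martingale \cite[Theorem 7.1.4]{EK}. The limit is independent of the initial data, as one sees from the exponential martingales. Hence $(\psi_0,M^D)$ converges locally in law to the data of \eqref{MV}.

By \eqref{four} and Burkholder's inequality, $M^D(x)$ and $\psi(x)$ have bounded fourth moments. The solution map is Lipschitz in the weighted norm. So $\psi$ converges to the solution of \eqref{MV}, together with its covariance. Thus $\mathsf u$ is a fixed point of the map $\mathcal T$ that sends $\mathsf u$ to $(\Sp[\psi_t])_t$.

{\bf Step 3: Uniqueness.} The linearized flow of \eqref{MV} is bounded on $\ell^2(\Z^d)$. The Poincar\'e inequality for $\sum_xg(x)\psi_t(x)$ and $\sum_xg(x)F(\psi_t(x))$ gives
\begin{equation}\label{poin}
\|\Sp[\psi_t]\|_\infty+\|\Sp[F(\psi_t)]\|_\infty\le C+C\int_0^t\|\mathsf u_s\|_\infty ds .
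\end{equation}
The iterates $\mathcal T^n0$ are therefore uniformly bounded.

Realize $dM$ by applying the multiplier $\sqrt{2\nu\mathsf u_t}$ to a white noise, and use the same white noise for two inputs $\mathsf u,\mathsf u'$. By \eqref{tri}, stationarity and Gr\"onwall's lemma,
\[
\|\sqrt{(\mathcal T\mathsf u)_t}-\sqrt{(\mathcal T\mathsf u')_t}\|_2^2\le\E|\psi_t(0)-\psi_t'(0)|^2\le C\int_0^t\|\sqrt{\mathsf u_s}-\sqrt{\mathsf u_s'}\|_2^2\,ds .
\]
So every limit point equals $\lim_n\mathcal T^n0$. We call this bounded function $u^\lambda$. In the equation for the covariance, damping and forcing cancel, which leaves $|\partial_tu^\lambda|\le2\lambda(u^\lambda\,\Sp[F(\psi)])^{1/2}$. This is bounded by \eqref{poin}. \qed

\section{Duhamel expansions}

We study \eqref{MV} on $[0,t_*]$ for a given $\mathsf u$. Let $\phi$ be the solution with the same data and no nonlinear term. Its spectral density $v$ solves
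\begin{equation}\label{v}
\partial_tv=2\nu(\mathsf u-v),\qquad v_0=u_0 .
\end{equation}
Define $Y$ by $Y_0=0$ and $\partial_tY=-2\nu Y+\lambda^2\Phi$, where
\begin{equation}\label{Phi}
\Phi_t(k)=4\bo(k)\int_0^t\!\!\int e^{-3\nu(t-s)}\cos\big((t-s)\Omega\big)\,\mathcal N[v_s](k,p)\,dp\,ds .
\end{equation}
Finally, let
\[
L(\eta)=1+\sup_{k\in\T^d,\ \alpha\in\mathbb R}|\bo(k)|\int\frac{dp}{|\omega(p)+\omega(k-p)-\alpha|+\eta}.
\]

\begin{proposition}\label{gauss}
Fix positive constants $c_0,U,T,C_0$. Suppose that $t_*\le T\lambda^{-2}$, that $c_0\le u_0,\mathsf u\le U$, and that
\[
\lambda^2\LL^{60}\le\eta\le\min(1,\nu+t_*^{-1}),\qquad L(\eta)\le C_0\LL^3,\qquad\int_0^{t_*}\|\partial_tv\|_\infty dt\le\LL^4 .
\]
Put $\rho=\LL^{14}\lambda\eta^{-1/2}$. For small $\lambda$ and all $t\le t_*$,
\begin{equation}\label{gaussout}
\|\Sp[\psi_t]-v_t-Y_t\|_\infty\le C\rho^4,\qquad\|\psi_t(x)-\phi_t(x)\|_{L^2(\mathbb P)}\le C\rho .
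\end{equation}
\end{proposition}

Note that $\lambda\le\rho\le\LL^{-16}$. We write $O(\lambda^\infty)$ for a quantity that is $O(\lambda^K)$ for every $K$. Let $\NN=\lceil\LL\rceil$, so that $(C\rho)^{\NN}=O(\lambda^\infty)$. Define $I_0g(t)=\int_0^te^{(t-s)(A-\nu)}g(s)ds$, $I=I_0\nabla$, and
\[
\phi_0=\phi,\qquad\phi_n=\lambda I\sum_{a+b=n-1}\phi_a\phi_b,\qquad\Psi=\sum_{n\le\NN}\phi_n .
\]
From now on the subscript of $\phi$ denotes the order. All these fields are stationary, and they are centered because $\nabla$ kills constants.

\subsection{Estimates of the cumulants}
For $\n=(n_1,\dots,n_m)$ with $m\ge2$, put $n=\sum n_j$. Write the joint cumulant of $\phi_{n_1}(t,x_1),\dots,\phi_{n_m}(t,x_m)$ as $\int\kappa_\n(t,k)e^{i\sum k_j\cdot x_j}$, integrated over $\{\sum k_j=0\}$ with normalized measure. For $n=0$ the only nonzero term is $\kappa_{(0,0)}=v$.

Only $\phi_0$ has a martingale part, and its bracket is deterministic. For $n\ge1$, It\^o's formula and the formula for a cumulant with a product in one slot therefore give
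\[
\partial_t\kappa_\n=\Big(i\sum_j\omega(k_j)-m\nu\Big)\kappa_\n+\Sigma_\n,\qquad\kappa_\n(0)=0,
\]
where
\begin{multline}\label{hier}
\Sigma_\n=i\lambda\sum_{j=1}^m\bo(k_j)\sum_{a+b=n_j-1}\Big[\int\kappa_{(a,b,\n_{j^c})}(p,k_j-p,k_{j^c})\,dp\\
+\sum_{\mathcal I,\mathcal I'}\kappa_{(a,\n_{\mathcal I})}(*,k_{\mathcal I})\,\kappa_{(b,\n_{\mathcal I'})}(*,k_{\mathcal I'})\Big].
\end{multline}
Here $(\mathcal I,\mathcal I')$ runs over ordered partitions of $j^c=\{1,\dots,m\}\setminus\{j\}$ into two nonempty sets, and $*$ is fixed by the zero sum condition. Induction on $n$ shows that the $\kappa_\n$ exist as bounded functions. It also shows that they vanish unless $m\le n+2$ and $m\equiv n$ mod $2$.

\begin{lemma}\label{cum}
If $1\le a+b\le2\NN$, then $|\kappa_{(a,b)}|\le C\rho^{a+b}$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
Let $\chi=\mathbf 1_{[0,t_*]}$. Extend $\Sigma_\n$ by zero outside $[0,t_*]$. For $n\ge1$, extend $\kappa_\n$ as the time convolution of $\Sigma_\n$ with $\chi(s)e^{s(i\sum\omega(k_j)-m\nu)}$. With $\tilde g$ the Fourier transform in time, put
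\[
\|g\|_{r}=\frac1{2\pi}\int\langle\alpha\rangle^{r}\sup_k|\tilde g(\alpha,k)|\,d\alpha,\qquad r\in\{0,-1\}.
\]
The norm $\|\cdot\|_0$ is submultiplicative and dominates the supremum norm.

The transform of the convolution kernel is at most $C(|\alpha-\sum\omega(k_j)|+\eta)^{-1}$, and $|\sum\omega(k_j)|\le md$. Bounding it by its supremum in $k$, or integrating it in $p$, we get
\begin{equation}\label{two}
\begin{gathered}
\|\kappa_\n\|_0\le Cm\eta^{-1}\|\Sigma_\n\|_{-1},\\
\Big\|\bo(k_j)\int\kappa_\n(p,k_j-p,\dots)\,dp\Big\|_0\le CmL(\eta)\|\Sigma_\n\|_{-1}.
\end{gathered}
\end{equation}

Let $\beta$ be $\chi$ times a product of at most two factors $v$. Integration by parts gives $\sup_k|\tilde\beta(\alpha,k)|\le C\LL^8\min(t_*,|\alpha|^{-1})$. The convolution of $\min(t_*,|\alpha|^{-1})$ with $\langle\alpha\rangle^{-1}$ is at most $C\LL$. Hence
\begin{equation}\label{BV}
\|\beta\|_{-1}\le C\LL^9,\qquad\|\beta g\|_{-1}\le C\LL^9\|g\|_0 .
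\end{equation}

We claim that, for $1\le n\le2\NN$,
\begin{equation}\label{ind}
\|\Sigma_\n\|_{-1}\le(m-1)!\,\eta^{2-m/2}\rho^n .
\end{equation}
Assume this for smaller $n$. Then \eqref{two} gives $\|\kappa_{\n'}\|_0\le Cm'(m'-1)!\,\eta^{1-m'/2}\rho^{n'}$ for a cumulant with $m'$ slots and order $1\le n'<n$.

There are $n$ triples $(j,a,b)$ in \eqref{hier}. For each of them, the integral involves $m+1$ slots and order $n-1$, and vanishes if $n=1$. By \eqref{two} and \eqref{BV} it contributes at most
\[
C\lambda\LL^9\,mL(\eta)\,m!\,\eta^{2-(m+1)/2}\rho^{n-1}.
\]
For this term we may replace $\LL^9$ by $\LL$, since $\beta=\chi$.

In the products, the two factors have $m+1$ slots and order $n-1$ in total. We put any factors of order zero into $\beta$. Since $\sum_i\binom{m-1}i\,i!\,(m-1-i)!\le m(m-1)!$, the products contribute at most
\[
C\lambda\LL^9m^3(m-1)!\,\eta^{2-(m+1)/2}\rho^{n-1}.
\]
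Now $m,n\le C\LL$ and $\lambda\eta^{-1/2}=\rho\LL^{-14}$. So the total is at most $C\LL^{-1}$ times the right side of \eqref{ind}. This proves the claim for small $\lambda$. The lemma is the case $m=2$.
\end{proof}

For $m=3$ and $n=1$, the sum of the sources \eqref{hier} at $(p,q,-k)$ is $-2i\lambda\mathcal N[v](k,p)$. Inserting this in the equations with $m=n=2$ shows that $\sum_{a+b=2}\kappa_{(a,b)}=Y$. Odd orders vanish, so Lemma \ref{cum} gives
\begin{equation}\label{poly}
\|\Sp[\Psi(t)]-v_t-Y_t\|_\infty\le C\rho^4,\qquad\|\Psi(t,x)-\phi(t,x)\|_{L^2(\mathbb P)}\le C\rho .
\end{equation}

\subsection{Estimates of the remainder}

\begin{lemma}\label{rem}
Uniformly in $t\le t_*$, $\|\psi(t,0)-\Psi(t,0)\|_{L^2(\mathbb P)}=O(\lambda^\infty)$.
\end{lemma}

\begin{proof}
{\bf Step 1: The derivative of the expansion.} For $h\in L^2([0,t_*]\times\Z^d)$, let a prime denote the derivative with respect to $\phi$ in the direction $I_0h$. Then $\phi_n'[h](t,x)=\langle K_n(t,x),h\rangle$, where $K_n(t,x)$ is an $L^2$ valued polynomial of degree $n$ in $\phi$.

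Add $\theta\lambda\,dB$ to $dM$, where $dB$ is an independent space-time white noise and $|\theta|\le1$. This changes the supremum and the variation of $v$ by at most $T$. The proof of Lemma \ref{cum} still applies, so $\|\phi_n(t,x)\|_2\le C\rho^n$ for all such $\theta$. This random variable is a polynomial of degree $n+1$ in $\theta$. By Bernstein's inequality, its derivative at $0$ has norm at most $C(n+1)\rho^n$. The square of that norm is $\lambda^2\E\|K_n(t,x)\|^2$. Hypercontractivity gives, for $p\ge2$ and $n\le\NN$,
\begin{equation}\label{hyp}
\|\phi_n(t,x)\|_p+\lambda\big\|\,\|K_n(t,x)\|\,\big\|_p\le C(n+1)p^{(n+1)/2}\rho^n .
\end{equation}

We have $\Psi=\phi+\lambda I[\Psi^2-e]$, where $e=\sum\phi_a\phi_b$ over $a,b\le\NN$ with $a+b\ge\NN$. Summing over the same pairs in $\mathsf E$, put
\[
\mathsf K=\sum_{n\le\NN}\|K_n\|,\qquad\mathsf E=2\sum|\phi_a|\,\|K_b\|,\qquad\mathsf X=|\Psi|\mathbf 1_{|\Psi|>R/2}.
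\]
For each fixed $p$, \eqref{hyp} shows that in $L^p(\mathbb P)$
\begin{equation}\label{sizes}
\Psi=O(1),\qquad\mathsf K=O(\lambda^{-1}),\qquad e,\ \mathsf E,\ \mathsf X=O(\lambda^\infty).
\end{equation}

{\bf Step 2: An exact solution in a box.} Let $\mathcal B=\{|x|\le\lambda^{-3-\varsigma}\}$ and $\mathcal H=L^2([0,t_*]\times\mathcal B)$. For $g\in\mathcal H$ put $r_g=\Psi'[\lambda\nabla g]$ and $\tilde\psi=\Psi+r_g$. Differentiating the equation for $\Psi$, we find
\[
\tilde\psi=\phi+\lambda I\big[\tilde\psi^2-r_g^2-e-e'[\lambda\nabla g]+g\big].
\]
Let $H(z)=F(z)-z^2$. The bracket equals $F(\tilde\psi)$ on $\mathcal B$ if
\begin{equation}\label{fix}
g=\mathbf 1_{\mathcal B}\big(e+e'[\lambda\nabla g]+r_g^2+H(\Psi+r_g)\big).
\end{equation}
We have the pointwise bounds
\begin{gather*}
|r_g|\le\mathsf K\|g\|,\qquad|e'[\lambda\nabla g]|\le\mathsf E\|g\|,\\
|H(\Psi)|\le C\mathsf X^2,\qquad|H'(\Psi+r)|\le C(\mathsf X+|r|).
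\end{gather*}
So the right side of \eqref{fix} has norm at most $\|e\|+C\|\mathsf X^2\|$ at $g=0$. On the ball of radius $\lambda^K$ its Lipschitz constant is at most $\|\mathsf E\|+C\|\mathsf{XK}\|+C\lambda^K\|\mathsf K^2\|$. All these norms are in $\mathcal H$. Fix any large $K$. By \eqref{sizes} and Markov's inequality, outside an event of probability $O(\lambda^\infty)$, the contraction principle gives a solution of \eqref{fix} with $\|g\|\le\lambda^K$.

{\bf Step 3: Finite speed of propagation.} When $g$ exists, $w=\psi-\tilde\psi$ vanishes at $t=0$. At distance more than $3$ from the complement of $\mathcal B$,
\[
|\partial_tw(x)|\le\Theta\max_{|y-x|\le3}|w(y)|,\qquad\Theta=C(1+\lambda R).
\]
Iterate this $j=\lfloor\lambda^{-3-\varsigma}/4\rfloor$ times. Since $j\gg\Theta t_*$,
\[
|w(t,0)|\le\Theta\,2^{-j}\int_0^{t_*}\sum_{x\in\mathcal B}\big(|\psi|+|\Psi|+\mathsf K\big)ds .
\]
We have $\psi=\phi+\lambda I[F(\psi)]$, $|F|\le CR^2$ and $\|e^{tA}\|_{\ell^\infty\to\ell^\infty}\le C\langle t\rangle^d$. Hence the fourth moments of $\psi$ are polynomially bounded in $\lambda^{-1}$. On the good event we get $\|\psi(t,0)-\Psi(t,0)\|_2\le C\lambda^{K-1}$. On its complement we use H\"older's inequality. As $K$ is arbitrary, the lemma follows.
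\end{proof}

To pass to a bound that is uniform in $k$, we use locality. By the \emph{data at $y$} we mean $\psi_0(y)$ and the path $M(y)$.

\begin{lemma}\label{loc}
Let $X(0)$ be a function of the data at the sites $|y|\le l$, and let $X(x)$ be its translates. Then $\|\Sp[X]\|_\infty\le C_l\,\E X(0)^2$, with $C_l=(U/c_0)(2l+1)^d$.
\end{lemma}

\begin{proof}
The variance of $\langle h_0,\psi_0\rangle+\int\langle h_s,dM_s\rangle$ lies between $c_0$ and $U$ times $\|h_0\|^2+2\nu\int\|h_s\|^2ds$. Let $\mathcal G_x$ be the Gaussian space spanned by the data within distance $l$ of $x$, and let $\Pi_x$ be the orthogonal projection on it. Each site belongs to $(2l+1)^d$ boxes. So $\|\sum\xi_x\|_2^2\le C_l\sum\|\xi_x\|_2^2$ for $\xi_x\in\mathcal G_x$, which by duality means $\sum_x\Pi_x\le C_l$.

On the $n$-th chaos, $n\ge1$, conditional expectation given $\mathcal G_x$ is $\Pi_x^{\otimes n}\le\Pi_x\otimes1^{\otimes(n-1)}$. The sum of the conditional expectations is thus at most $C_l$ on centered variables. By duality again, $\operatorname{Var}\sum g(x)X(x)\le C_l\|g\|_{\ell^2}^2\,\E X(0)^2$.
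\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
Let $r=\psi(t,0)-\Psi(t,0)$. Let $r^{(l)}$ be the same quantity with the data outside $|y|\le l$ set to zero. Then
\begin{equation}\label{tail}
\|r-r^{(l)}\|_2\le\exp\big(\lambda^{-3-\varsigma}-l/2\big).
\end{equation}
Indeed, in the norm $\sum_xe^{-|x|}\|\cdot(x)\|_p$ the field $\phi$ changes by at most $C\sqrt p\,e^{C(1+t_*)-l/2}$. For $\psi$, Gr\"onwall's lemma costs a further factor $e^{C\Theta t_*}$. Each $\phi_n$ is a sum of at most $4^n$ multilinear terms in $\phi$, and $I$ has norm at most $e^{Ct_*}$ both for this norm and for $\sup_x\|\cdot(x)\|_p$. Telescoping and H\"older's inequality with $p=2(n+1)$ cost a factor $e^{C\NN(1+t_*+\ln\NN)}$. This proves \eqref{tail}.

Take $l_j=2^j\lambda^{-4-\varsigma}$ and write $r=r^{(l_0)}+\sum_{j\ge1}(r^{(l_j)}-r^{(l_{j-1})})$. Apply Lemma \ref{loc} to each term. By Lemma \ref{rem}, \eqref{tail} and \eqref{tri}, we get $\|\Sp[\psi(t)-\Psi(t)]\|_\infty=O(\lambda^\infty)$. Together with \eqref{poly} and \eqref{tri}, this gives \eqref{gaussout}.
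\end{proof}

\section{Dispersive estimates}

In this section and the next, $d\ge3$. We take $k^1\in(-\pi,\pi]$. For a small fixed $\delta>0$ put
\[
J=\{k:\big||k^1|-k_*\big|\le\delta\},\qquad\mathcal K_0=\{k:\operatorname{dist}(k^1,Z)\ge2\delta\}.
\]
Let $\mathcal S_k=\{p:|p^1-k^1/2|\le\delta\}$ for $k\in J$, and $\mathcal S_k=\emptyset$ otherwise. Since $k_*/2\notin Z$, we can choose $\delta$ so that
\begin{equation}\label{decay}
p\in\mathcal S_k\ \Longrightarrow\ p,q\in\mathcal K_0,\quad\bo(k)\bo(p)\ge c,\quad\bo(k)\bo(q)\ge c .
\end{equation}
The reason for isolating $\mathcal S_k$ is that, at $k=(k_*,\frac\pi2,\dots,\frac\pi2)$, the function $\Omega$ vanishes on the whole hyperplane $p^1=k_*/2$.

\begin{lemma}\label{res}
In the statements below $\ell\ge0$, and $k\in G$ when $\ell=0$.
\begin{enumerate}
\item[(a)] $L(\eta)\le C(1+|\ln\eta|)^3$ for $0<\eta\le1$.
\item[(b)] $|\bo(k)|\,\mu_{k,\ell}(\T^d\setminus\mathcal S_k)\le C$.
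\item[(c)] If $|\bo(k)|\ge\epsilon$, then $\mu_{k,\ell}\{p\notin\mathcal S_k:p^1\in\mathsf I\}\le C_\epsilon|\mathsf I|^{1/5}$ for every interval $\mathsf I$.
\item[(d)] For $k\in G$ there is a finite measure $\mu_{k,0}$, with absolutely continuous $p^1$ marginal, such that $\mu_{k',\ell}\to\mu_{k,0}$ weakly as $(k',\ell)\to(k,0)$. The measures $\frac{1-\cos t\Omega}{t\Omega^2}dp$ at $k'$ have the same limit as $(k',t)\to(k,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\bo(k)\ne0$. Put $\sigma=\sin(k^1/2)$ and $\gamma=\cos(k^1/2)>0$, so that $\bo(k)=2\sigma\gamma$. Write $p^1=k^1/2+y$ and $\xi=\cos y$. The addition formulas give
\[
\omega(p)+\omega(q)=f(\xi)+\sum_{j=2}^dc_j\cos\theta_j,
\]
where $\theta_j$ is a translate of $2p^j$ for fixed $k,y$, and
\begin{align*}
f(\xi)&=\sigma\xi\big[d-1+6\gamma^2(1-\xi^2)+2\sigma^2\xi^2\big],\\
c_j^2&=\sigma^2\xi^2\cos^2k^j+\gamma^2(1-\xi^2)\sin^2k^j .
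\end{align*}
Let $a=\max_jc_j\le1$ and $b=\min(|\sigma\xi|,\gamma|\sin y|)$. Then $c_j\ge b\ge\frac14|\bo(k)\sin2y|$.

{\bf Step 1: Proof of (a).} Integrating in $\theta_2,\theta_3$ produces two Bessel functions $J_0(sc_j)=O(\langle sc_j\rangle^{-1/2})$. Hence
\[
\Big|\int e^{is(\omega(p)+\omega(q))}dp\Big|\le C\int\frac{dy}{\langle s\bo(k)\sin2y\rangle}\le\frac{C\ln(2+|s|)}{\langle s\bo(k)\rangle}.
\]
The set $\{|\omega(p)+\omega(q)-\alpha|\le r\}$ has measure at most $Cr$ times the integral of this bound over $|s|\le1/r$. This is at most $Cr\ln^2(2+1/r)/|\bo(k)|$. Summing over dyadic $r\in[\eta,1]$ gives (a).

{\bf Step 2: The transverse density.} Let $g=g(k,E,y)$ be the density at $z=E-f(\xi)$ of $\sum c_j\cos\theta_j$, for independent uniform angles. It vanishes unless
\begin{equation}\label{supp}
|E-f(\xi)|\le\sum_jc_j\le(d-1)a .
\end{equation}
The product $P(\xi)=\prod_{\pm}(E-f\pm c_2\pm\dots\pm c_d)$ is a polynomial in $\xi$ of bounded degree. Take $\xi=i\beta$ with $0<\beta\le\gamma$. Then $|\operatorname{Im}f|\ge|\sigma|\beta(d-1+4\gamma^2)$. Also $c_j^2$ is real and at least $-\sigma^2\beta^2$, so $|\operatorname{Im}c_j|\le|\sigma|\beta$. Every factor of $P$ thus has modulus at least $4|\sigma|\gamma^2\beta$. In particular $P\not\equiv0$. For $d=3$ and $0<r\le1$, the choice $\beta=r\gamma$ and the equivalence of norms on polynomials give
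\[
\sup_{[-r,r]}|P|\ge c(|\sigma|\gamma^3r)^4 .
\]
Put $\mathfrak h_r=\ln(\sup_{[-r,r]}|P|/|P|)$. By the Remez inequality, $r^{-1}\int_{-r}^r\mathfrak h_r^s\,d\xi\le C_s$ for all $s<\infty$. We claim that, for $|\xi|\le r\le1$,
\begin{equation}\label{dens}
g\le Ca^{-1/3}b^{-2/3}\Big[\ln\Big(2+\frac a{|\sigma|\gamma^3r}\Big)+\mathfrak h_r\Big].
\end{equation}
For $d\ge4$ this holds without the bracket, by Fourier inversion and H\"older's inequality with three Bessel functions in $L^3$. For $d=3$, $g$ is a complete elliptic integral $\mathbf K$. With $\varkappa^2=((c_2+c_3)^2-z^2)/(4c_2c_3)$, the quantity $\pi^2\sqrt{c_2c_3}\,g$ equals $\mathbf K(\varkappa)$ for $\varkappa<1$ and $\varkappa^{-1}\mathbf K(\varkappa^{-1})$ for $\varkappa>1$. Therefore
\[
g\le\frac C{\sqrt{c_2c_3}}\Big(1+\ln_+\frac{4c_2c_3}{|z^2-(c_2-c_3)^2|}\Big)\le\frac C{\sqrt{ab}}\Big(1+\ln_+\frac{16a^4}{|P|}\Big),
\]
which gives \eqref{dens}.

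In the next two steps we assume \eqref{supp} and $|E-\omega(k)|\le\epsilon_0|\bo(k)|$, with $\epsilon_0$ small. In particular $|E|\le C|\sigma|\gamma$.

{\bf Step 3: The region $|\xi|\le\frac12$.} Put $\Delta=|E|+\gamma\max_{j\ge2}|\sin k^j|$. We first show that
\begin{equation}\label{alow}
a\ge c(\Delta+|\sigma\xi|).
\end{equation}
If $b=|\sigma\xi|$, then $|\sigma\xi|\le a$. Otherwise $a\ge\gamma/2$, and $|\sigma\xi|\le|f|\le|E|+Ca\le Ca$. In both cases $|E|\le|f|+Ca\le Ca$. Finally $\gamma|\sin k^j|\le2c_j$, and \eqref{alow} follows.

Next, $c_j\le|\sigma\xi|+\gamma|\sin k^j|$ and $|f|\ge|\sigma\xi|(d-1+4\gamma^2)$. So \eqref{supp} forces
\[
|\xi|\le r:=\min\Big(\frac12,\frac{d\Delta}{|\sigma|\gamma^2}\Big).
\]
Where $b=|\sigma\xi|$, use \eqref{dens} with this $r$. By \eqref{alow}, $\zeta=a/(|\sigma|\gamma^3r)\ge c$, and hence
\[
|\bo(k)|g\le C|\xi|^{-2/3}(r\zeta)^{-1/3}\big(\ln(2+\zeta)+\mathfrak h_r\big)\le Cr^{-1/3}|\xi|^{-2/3}(1+\mathfrak h_r).
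\]
Elsewhere $b\ge\gamma/2$. Using \eqref{dens} with $r=1$, and $a\ge c|\sigma\xi|$, we get
\[
|\bo(k)|g\le C|\sigma|^{2/3}\gamma^{1/3}|\xi|^{-1/3}\Big(\ln\frac3{|\sigma|\gamma^3}+\mathfrak h_1\Big).
\]
Both bounds have integrals at most $C$ on their ranges, by H\"older's inequality.

{\bf Step 4: The region $|\xi|>\frac12$.} Let $\mathcal O$ be a neighborhood of the two points $(k^1,y)=(\pm k_*,0)$. We claim that, for $\epsilon_0$ small in terms of $\mathcal O$,
\begin{equation}\label{alow2}
a\ge c_{\mathcal O}|\sigma|\quad\text{outside }\mathcal O .
\end{equation}
Otherwise there is a sequence outside $\mathcal O$ with $\epsilon_0\to0$ and $a/|\sigma|\to0$. Along it $\cos k^j\to0$ for all $j\ge2$, then $\gamma\sin y\to0$, and also $(\omega(k)-f)/\sigma\to0$. At a limit point,
\[
2\gamma(d-1+4\sigma^2\gamma^2)=\xi(d-1+2\sigma^2\xi^2),\qquad\gamma\sin y=0 .
\]
Since $|\xi|\ge\frac12$, this forces $\gamma>0$ and $\xi=1$. Then \eqref{root} holds, so the limit point is $(\pm k_*,0)$. This contradiction proves \eqref{alow2}.

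By \eqref{dens} with $r=1$ and \eqref{alow2}, outside $\mathcal O$ we have
\[
|\bo(k)|g\le C|\sin y|^{-2/3}\Big(\frac{|\sigma|\gamma}a\Big)^{1/3}\Big[\ln\Big(2+\frac a{|\sigma|\gamma^3}\Big)+\mathfrak h_1\Big]\le C_{\mathcal O}\frac{1+\mathfrak h_1}{|\sin y|^{2/3}} .
\]
Its integral in $y$ is again bounded.

{\bf Step 5: Conclusion.} Take for $\mathcal O$ the set corresponding to $p\in\mathcal S_k$. Steps 3 and 4 show that, outside $\mathcal S_k$, the density of $\Omega$ on the window $|\Omega|\le\epsilon_0|\bo(k)|$ is at most $C/|\bo(k)|$. Outside this window, $\ell/(\ell^2+\Omega^2)\le C/|\bo(k)|$. This proves (b).

If $|\bo(k)|\ge\epsilon$, then $|\omega(k)|\ge\epsilon^3$. On a smaller window, depending on $\epsilon$, \eqref{alow} and \eqref{alow2} give $a\ge c_\epsilon$ outside $\mathcal O$. There
\begin{equation}\label{UI}
g\le C_{\epsilon,\mathcal O}|\sin2y|^{-2/3}(1+\mathfrak h_1),
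\end{equation}
which is bounded in $L^{5/4}(dy)$. Outside the window the kernel is bounded. This proves (c).

For (d), shrink $\mathcal O$ so that \eqref{UI} holds for all $y$ and all $(k',E)$ near $(k,\omega(k))$. Let $\varphi$ be continuous, and let $g^\varphi(k',E,y)$ be the transverse density weighted by $\varphi$. For all but finitely many $y$ we have $P(\xi)\sin2y\ne0$. Then $E$ is a regular value in the transverse variables, and $g^\varphi$ is continuous in $(k',E)$. By \eqref{UI} and Vitali's theorem, $\int g^\varphi\,dy$ is continuous near $(k,\omega(k))$. Define
\[
\int\varphi\,d\mu_{k,0}=\pi\int g^\varphi(k,\omega(k),y)\,\frac{dy}{2\pi}.
\]
Both kernels in (d) are approximate identities of mass $\pi$ that tend to zero uniformly away from the origin, so (d) follows. The proofs of (b) and (c) apply to this measure as well.
\end{proof}

\section{Estimates of the collision operators}

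We call $(w_n)$ an \emph{approximating sequence} on $[0,T_n]$ if $0\le w_n\le\bar M$ for some constant $\bar M\geq1$, and
\[
\partial_\tau w_n=\mathcal C_{\ell_n}(w_n)+r_n,\qquad w_n(0)=u_0,\qquad0\le\ell_n\to0,\qquad\|r_n\|_\infty\to0 .
\]
When $\ell_n=0$, $w_n$ is defined on $G$. When $\ell_n>0$, null sets of $k$ play no role and are discarded.

\begin{proposition}\label{kin}
For $\ell=0$, equation \eqref{KE} has a local solution, and solutions are unique. Let $u$ be a solution on $[0,T]$. There are $0<c_1<U_1$, depending only on $d,T,u_0$ and $\sup u$, with the following property. Every approximating sequence with $T_n\le T$ satisfies $c_1\le w_n\le U_1$ for large $n$, and $w_n-u\to0$ uniformly on $[0,T_n]\times\mathcal K$ for all compact $\mathcal K\subset G$.
\end{proposition}

\begin{proof}
{\bf Step 1: A priori bounds.} Let $w\ge0$ solve $\partial_\tau w=\mathcal C_\ell(w)+r$, and let $M(\tau)$ be its supremum up to time $\tau$. Splitting the integral at $\mathcal S_k$, write
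\begin{equation}\label{split}
\partial_\tau w=\Gamma(h-w)+\mathcal C^{\rm reg}(w)+r,
\end{equation}
where
\[
\Gamma=4\bo(k)\int_{\mathcal S_k}\big(\bo(p)w(q)+\bo(q)w(p)\big)d\mu_{k,\ell}.
\]
By \eqref{decay}, $\Gamma\ge0$, and $\Gamma=0$ outside $J$. The function $h$ is a weighted average of $\bo(k)/(\bo(p)/w(p)+\bo(q)/w(q))$ over $\mathcal S_k$. Thus
\[
c\inf_{\mathcal K_0}w\le h\le C\sup_{\mathcal K_0}w .
\]
By Lemma \ref{res}(b), $-CMw\le\mathcal C^{\rm reg}(w)\le CM^2$.

Integrate \eqref{split} first for $k\notin J$, which includes $\mathcal K_0$, and then for $k\in J$. We obtain
\begin{gather}
M(\tau)\le C\|u_0\|_\infty+C\int_0^\tau M^2+C\tau\|r\|_\infty,\label{up}\\
w(\tau)\ge c\,e^{-CM(\tau)\tau}\min u_0-C\tau\|r\|_\infty .\label{low}
\end{gather}
The constants do not depend on $\ell$.

{\bf Step 2: Convergence on a common interval.} Suppose that all $T_n$ are equal. We use half-relaxed limits, as in \cite{BP}. Let $\overline w(\tau,k)$ and $\underline w(\tau,k)$ be the upper and lower limits of $w_n(\tau,k')$ as $n\to\infty$ and $k'\to k$. Put $e=\overline w-\underline w$. Let $\mathsf e(\tau)$ be the supremum of $e$ on $[0,\tau]\times G$, and $\mathsf e_0(\tau)$ its supremum on $[0,\tau]\times(G\setminus J)$. By \eqref{low}, $\underline w\ge c$. In this step constants depend on $\bar M$ and the interval.

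Fix $k\in G$ and put $s_k=\mu_{k,0}(\mathcal S_k)$. Write $\mathcal C_{\ell_n}(w_n)=\mathsf a_n-\mathsf b_nw_n$, with $\mathsf a_n$ the gain term. By Lemma \ref{res}(d), limits of integrals against $\mu_{k',\ell_n}$ lie between the $\mu_{k,0}$ integrals of the lower and upper limits of the integrands. Moreover, $\mu_{k,0}$ does not charge $\{p\notin G\}\cup\{q\notin G\}$. Using Lemma \ref{res}(b) and \eqref{decay}, we find that as $n\to\infty$ and $k'\to k$:
\begin{itemize}
\item the oscillations of $\mathsf a_n$ and $\mathsf b_n$ are asymptotically at most $C(\mathsf e+s_k\mathsf e_0)$;
\item $\liminf\mathsf b_n\ge cs_k-C$.
\end{itemize}
Subtract the equations along two such sequences and apply Fatou's lemma. Since $u_0$ is continuous,
\[
e(\tau,k)\le C\int_0^\tau e^{-cs_k(\tau-\tau')}\big(\mathsf e(\tau')+s_k\mathsf e_0(\tau')\big)d\tau' .
\]
Outside $J$ we have $s_k=0$, so $\mathsf e_0\le C\int_0^\tau\mathsf e$. In general $\mathsf e\le C\int_0^\tau\mathsf e+C\mathsf e_0$. Gr\"onwall's lemma gives $\mathsf e=0$.

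On compact subsets of $G$ the $w_n$ are uniformly Lipschitz in $\tau$. They therefore converge locally uniformly to a continuous function, which solves \eqref{KE} with $\ell=0$.

By \eqref{up}, the solutions with $\ell>0$ exist and are uniformly bounded on a common interval. This gives local existence. Interlacing two solutions gives uniqueness. Interlacing $w_n$ with $u$ identifies the limit. For varying $T_n$, pass to a subsequence with $T_n\to T'$, work on $[0,T'']$ for $T''<T'$, and use the Lipschitz bound.

{\bf Step 3: A bound independent of $\bar M$.} Let $U=1+\sup u$. Choose $\epsilon\le\bar M^{-2}$ so small that $|\bo|\ge\epsilon$ on $J$. By Lemma \ref{res}(c), there is a compact set $\mathcal K\subset G$ containing $\mathcal K_0$ such that
\[
\mu_{k,\ell}\{p\notin\mathcal S_k:\ p\notin\mathcal K\text{ or }q\notin\mathcal K\}\le\bar M^{-2}\quad\text{if }|\bo(k)|\ge\epsilon .
\]
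By Step 2, $w_n\le U$ on $\mathcal K$ for large $n$. For $|\bo(k)|\ge\epsilon$, \eqref{split} then gives
\[
\partial_\tau w_n\le\Gamma(CU-w_n)+CU^2+CUw_n .
\]
Hence $w_n\le U'$ there, with $U'$ depending only on $d,U,T$.

Now let $|\bo(k)|<\epsilon$. The gain term contains $\bo(k)^2$, so it is at most $C\epsilon\bar M^2\le C$. In the loss term, either $|\bo(q)|\ge\epsilon$ or $|\bo(p)|\le|\bo(q)|+|\bo(k)|\le2\epsilon$. In both cases $|\bo(p)|w_n(q)\le U'+2$, and likewise with $p,q$ exchanged. So $\partial_\tau w_n\le C+C(U'+2)w_n$. This gives $U_1$, and \eqref{low} then gives $c_1$.
\end{proof}

\section{The proof of the main theorem}

\begin{proof}[Proof of (i)]
Existence and uniqueness are in Proposition \ref{kin}; let $c_1,U_1$ be its constants. Take $\mathsf u=u^\lambda$ in \eqref{MV} and \eqref{v}, so that $\Sp[\psi_t]=u^\lambda_t$. Let $t_*\le T\lambda^{-2}$ be the largest time such that
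\begin{equation}\label{boot}
\frac{c_1}2\le u^\lambda\le2U_1\ \text{ on }[0,t_*],\qquad\int_0^{t_*}\|\partial_tv\|_\infty dt\le\LL^4 .
\end{equation}
By \eqref{v}, $v$ obeys the same pointwise bounds. By Lemma \ref{res}(a), $L(\nu)\le C\LL^3$. Proposition \ref{gauss} with $\eta=\nu$ gives, in $L^\infty$,
\begin{equation}\label{uv}
u^\lambda-v=Y+O(\rho^4),\qquad\rho^4=\LL^{56}\lambda^4\nu^{-2}.
\end{equation}

Exchanging the time integrals in the definitions of $Y$ and $\Phi$, we have
\begin{align*}
Y_t&=4\lambda^2\bo(k)\int_0^t\!\!\int\mathcal N[v_s]\operatorname{Re}\frac{e^{-2\nu(t-s)}-e^{(i\Omega-3\nu)(t-s)}}{\nu-i\Omega}\,dp\,ds,\\
\int_0^t\Phi_s\,ds&=4\bo(k)\int_0^t\!\!\int\mathcal N[v_s]\operatorname{Re}\frac{1-e^{(i\Omega-3\nu)(t-s)}}{3\nu-i\Omega}\,dp\,ds .
\end{align*}
By the definition of $L(\nu)$, it follows that
\[
|Y_t|\le\frac{C\lambda^2\LL^3}\nu,\qquad\int_0^t\Phi_s\,ds=\int_0^t\mathcal C_{3\nu}(v_s)\,ds+O\Big(\frac{\LL^3}\nu\Big).
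\]

Put $\varepsilon=\LL^{56}\lambda^2/\nu\le\LL^{-4}$. From \eqref{v} and \eqref{uv},
\begin{equation}\label{var}
\int_0^{t_*}\|\partial_tv\|_\infty dt\le C(\LL^3+\varepsilon)\le\tfrac12\LL^4 .
\end{equation}
Moreover $2\nu\int_0^tY=\lambda^2\int_0^t\Phi-Y_t$. Hence both $u^\lambda_t$ and $v_t$ are within $O(\varepsilon)$ of $w(\lambda^2t)$, where
\[
w(\tau)=u_0+\int_0^\tau\mathcal C_{3\nu}(v_{\tau'\lambda^{-2}})\,d\tau' .
\]
On bounded subsets of $L^\infty$, the map $\mathcal C_{3\nu}$ has Lipschitz constant $CL(\nu)$. Therefore
\begin{equation}\label{app}
\partial_\tau w=\mathcal C_{3\nu}(w)+O\big(L(\nu)\varepsilon\big),\qquad L(\nu)\varepsilon\le C\LL^{-1}.
\end{equation}

Along any sequence $\lambda_n\to0$, the functions $w$ thus form an approximating sequence with $\ell_n=3\nu(\lambda_n)$ and $T_n=\lambda_n^2t_*$. By Proposition \ref{kin}, $c_1\le w\le U_1$ for large $n$. Together with \eqref{var}, this shows that the inequalities in \eqref{boot} are strict. Since $u^\lambda$ is continuous in time with values in $L^\infty$, we conclude that $t_*=T\lambda^{-2}$. The convergence now follows from Proposition \ref{kin}.
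\end{proof}

\begin{proof}[Proof of (ii)]
For fixed $\nu$ we have $L(\nu)\le1+\nu^{-1}$ in every dimension. The solution satisfies $\partial_\tau u\ge-Cu$, so $c_1\le u\le U_1$ on $[0,T]$ for some positive constants. Define $t_*$ by \eqref{boot}. The derivation of \eqref{var} and \eqref{app} is unchanged, and Gr\"onwall's lemma gives $\|w-u\|_\infty\le C\varepsilon$. This closes the bootstrap and proves the estimate.
\end{proof}

\begin{proof}[Proof of (iii)]
For $\nu=0$ we have $M=0$ and $v\equiv u_0$. Apply Proposition \ref{gauss} with $\mathsf u=u_0$, $t_*=t$ and $\eta=1/t$. It gives
\[
\frac{u^\lambda_t-u_0}{\lambda^2t}=4\bo(k)\int\frac{1-\cos t\Omega}{t\Omega^2}\,\mathcal N[u_0]\,dp+O(\LL^{56}\lambda^2t).
\]
The error is $O(\LL^{-4})$. By Lemma \ref{res}(d), the main term converges to $\mathcal C_0(u_0)$ locally uniformly on $G$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACG} I. Ampatzoglou, C. Collot and P. Germain, Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting, \emph{Amer. J. Math.} 147 (2025).
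\bibitem{BP} G. Barles and B. Perthame, Discontinuous solutions of deterministic optimal stopping time problems, \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 21 (1987).
\bibitem{CG} C. Collot and P. Germain, On the derivation of the homogeneous kinetic wave equation, \emph{Comm. Pure Appl. Math.} 78 (2025).
\bibitem{DH1} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation, \emph{Invent. Math.} 233 (2023).
\bibitem{DH2} Y. Deng and Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.
\bibitem{DK} A. Dymov and S. Kuksin, Formal expansions in stochastic model for wave turbulence 1: kinetic limit, arXiv:1907.04531.
\bibitem{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{EK} S. Ethier and T. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
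\bibitem{Fa} E. Faou, Linearized wave turbulence convergence results for three-wave systems, arXiv:1805.11269.
\bibitem{GH} R. Grande and Z. Hani, Rigorous derivation of damped-driven wave turbulence theory, \emph{Arch. Ration. Mech. Anal.} 250 (2026).
\bibitem{HRST} A. Hannani, M. Rosenzweig, G. Staffilani and M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation -- generalization for the inhomogeneous kinetic limit, arXiv:2210.17445.
\bibitem{Ja} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.
\bibitem{LM} J. Lukkarinen and M. Marcozzi, Wick polynomials and time-evolution of cumulants, arXiv:1503.05851.
\bibitem{LPV} J. Lukkarinen, S. Pirnes and A. Vuoksenmaa, Finite lattice kinetic equations for bosons, fermions, and discrete NLS, arXiv:2601.10486.
\bibitem{LS} J. Lukkarinen and H. Spohn, Weakly nonlinear Schr\"odinger equation with random initial data, \emph{Invent. Math.} 183 (2011).
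\bibitem{Ma} X. Ma, Almost sharp wave kinetic theory of multidimensional KdV type equations with $d\ge3$, arXiv:2204.06148.
\bibitem{Pi} G. Pisier, Probabilistic methods in the geometry of Banach spaces, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{ST} G. Staffilani and M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation, arXiv:2106.09819.
\end{thebibliography}

\end{document}
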